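# Uniform non-atomicity of higher-rank invariant measures on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma$ be a semigroup generated by at least nine multiplicatively independent integers, acting on $\mathbb T=\mathbb R/\mathbb Z$. We prove that $\mu\{0<\|x\|<\eta\}\to0$ as $\eta\to0$, uniformly over all $\Sigma$-invariant probability measures $\mu$. No entropy hypothesis is made. It follows that Furstenberg's conjecture for $\Sigma$ has no partially rigid or distal counterexample, and that limits of long periodic orbits have no atoms. It also follows that exponential sums over subgroups of $(\mathbb Z/q)^\times$ containing $\Sigma$ have a gap independent of $q$. The main tool is a quantitative Subspace Theorem in which the number of exceptional scales is polynomial in the dimension.

## 1. Introduction

Let $g_1,\dots,g_s\ge2$ be multiplicatively independent integers and $\Sigma$ the semigroup they generate. Let $\mathcal M$ be the set of $\Sigma$-invariant probability measures on $\mathbb T$. Furstenberg's conjecture, which grew out of [Fu], says that for $s\geq2$ the only non-atomic member of $\mathcal M$ is Lebesgue measure. Deninger [D] recast invariance as a system of functional equations for singular inner functions and constructed many atomless invariant *pre*measures. The underlying question is how rigid actual measures are.

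### Previous results

- Rudolph [R] and Johnson [J] proved the conjecture for ergodic measures of positive entropy. An effective version is in [BLMV].
- Einsiedler and Fish [EiF] removed the entropy hypothesis for semigroups of positive logarithmic density. These are never finitely generated.
- For finitely generated $\Sigma$, very little is known in entropy zero. Hochman [H] recently proved density of typical orbits under a single generator. Even a counterexample with discrete spectrum has not been excluded; Burton and Juschenko [BJ] bound the entropy decay of such hypothetical measures.
- Bourgain and Lindenstrauss asked whether long periodic orbits equidistribute (see [BP]). This is known for orbits of size at least $q^\varepsilon$, where $q$ is the denominator [BGK, B]. For prime $q$ and subgroups $G$ of polylogarithmic size, Konyagin's bound for exponential sums is $(1-c_\varepsilon(\log q)^{-1-\varepsilon})|G|$ (see [KS]).

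To my knowledge, it was not known for any finitely generated $\Sigma$ that long periodic orbits cannot converge to the point mass at $0$.

### New results

Write $\|x\|$ for the distance from $x\in\mathbb T$ to $0$.

**Theorem A.** *Let $s\ge9$. For every $\varepsilon>0$ there is $\eta>0$ such that*
$$\mu\{x:0<\|x\|<\eta\}\le\varepsilon\qquad\text{for all }\mu\in\mathcal M .$$

**Corollary B.** *Let $s\ge9$. There is $c=c(\Sigma)>0$ such that the following hold.*

1. *For every $\varepsilon>0$ there is $\eta>0$ with $\mu(I)\le\varepsilon+\max_{x\in I}\mu\{x\}$ for all $\mu\in\mathcal M$ and all arcs $I$ shorter than $\eta$. In particular, the non-atomic members of $\mathcal M$ form a weak-\* compact set.*
2. *Every limit of uniform measures on periodic orbits of size tending to infinity is non-atomic. Hence Furstenberg's conjecture for $\Sigma$ implies that long periodic orbits equidistribute.*
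3. *If $\mu\in\mathcal M$ is non-atomic, then $|\hat\mu(n)|\le1-c$ for all $n\ne0$. If $G$ is a nontrivial subgroup of $(\mathbb Z/q)^\times$ containing $g_1,\dots,g_s$, and $(b,q)=1$, then*
$$\Big|\sum_{g\in G}e^{2\pi i bg/q}\Big|\le(1-c)|G| .$$
4. *Every invariant coupling $\lambda$ of two distinct ergodic members of $\mathcal M$ satisfies $\int\|x-y\|\,d\lambda\ge c$.*
5. *No non-atomic $\mu\in\mathcal M$ is partially rigid. In particular, none has discrete spectrum.*
6. *Every ergodic, measure-distal $\mu\in\mathcal M$ is finitely supported.*

In Deninger's language, (1) says that the solutions $f_\mu$ of his functional equations attached to atomless probability measures form a compact family.

We do not prove Furstenberg's conjecture, and Theorem A does not cover $2\le s\le8$. The number $\eta$ is ineffective.

The Diophantine input is as follows. Let $S$ be a finite set of places of $\mathbb Q$ containing $\infty$, let $a=|S|$, and let $\mathbb Z_S$ be the ring of $S$-integers. For a polynomial $P$, let $|P|_1$ be the sum of the absolute values of its coefficients. Say that $P$ has *size* $\le H$ if it has integer coefficients and $|P|_1\le e^H$.

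A *system* of dimension $n$ and size $h\ge1$ consists, for each $v\in S$, of $n$ independent linear forms $L_{v,i}$ in $n$ variables, of size $\le h$, with *weights* $c_{v,i}\in[-1,1]$. A *solution at scale $N$* is a vector $x\in\mathbb Z_S^n$ with
$$|L_{v,i}(x)|_v\le e^{h-Nc_{v,i}}\qquad\text{for all }v,i .$$

**Theorem C.** *There is $K=K(a)$ with the following property. Let $k\ge2$, $0<\varepsilon\le1$ and $\Lambda=Kk^3\varepsilon^{-2}\log(2k/\varepsilon)$. There is a set $\mathcal E$ of at most $\Lambda\varepsilon^{-2}$ integers such that, for every system of dimension $n\le k$ and size $h$ with $\sum c_{v,i}\ge\varepsilon n$, a single proper subspace of $\mathbb Q^n$ contains all solutions at all scales $N=2^j\ge e^\Lambda h$ with $j\notin\mathcal E$.*

The best previous result is due to Evertse and Ferretti [EF, Theorem 2.3]. Its number of exceptional intervals contains the factor $4^nn^{10}$. Their theorem is better in $\varepsilon$ and allows algebraic coefficients, but our application needs polynomial dependence on the dimension.

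### Method

Each close approach of an orbit to $0$ gives an $S$-integer approximating the initial point. In §4 we deduce from Theorem C that a piece of orbit of diameter $Cn$ contains only $O(C\log C)$ distinct approaches of depth $n$. This fails for at most about $C^7$ dyadic values of $n$. Outside these values, approaches of depth about $n$ have mass at most about $C^{1-s}$. The masses are therefore summable over dyadic $n$ when $s-1>7$. For rational initial points, this use of the Subspace Theorem is related to the gcd bound of [BCZ].

Theorem C follows the strategy of Faltings and Wüstholz [FW], including Faltings' product argument [Fa]. That strategy descends through subvarieties of rapidly growing degree. We control the degree of their *equations*, and show that it grows by only a polynomial factor at each step. For this we compare Hilbert functions in the manner of Chardin–Philippon [CP] and Amoroso–Viada [AV].

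## 2. Tools

### 2.1 Filtered spaces

A *filtered space* is a finite-dimensional $\mathbb Q$-vector space $V$ with a filtration $(F_v^t)_{t\in\mathbb R}$ for each $v\in S$. We require an *adapted basis* for each $v$: a basis with real weights such that $F_v^t$ is spanned by the vectors of weight $\ge t$. A system makes the space of linear forms a filtered space.

The *degree* $\deg V$ is the sum of all weights at all places, and the *slope* is $\deg V/\dim V$. Subspaces, quotients and tensor products inherit filtrations. Degree is additive in exact sequences, and a filtration-preserving bijection cannot decrease it.

The space $V$ is *semistable* if no subspace has larger slope, or equivalently if no quotient has smaller slope. We use two facts from [FW].

- $V$ has a unique Harder–Narasimhan flag $0=V_0\subset V_1\subset\cdots$, whose successive quotients are semistable with strictly decreasing slopes.
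- A tensor product of semistable spaces is semistable, and slopes add. Hence symmetric and exterior powers of a semistable space are semistable.

Let $V^{\ge\varepsilon}$ be the last $V_i$ for which $V_i/V_{i-1}$ has slope $\ge\varepsilon$, or $0$ if there is none. Every nonzero subspace of $V/V^{\ge\varepsilon}$ has slope $<\varepsilon$. We prove the following statement, which contains Theorem C.

**Theorem C′.** *With $\Lambda$ and $\mathcal E$ as in Theorem C, consider any system of dimension $\le k$ and size $h$. Every solution at a scale $N=2^j\ge e^\Lambda h$ with $j\notin\mathcal E$ is annihilated by $V^{\ge\varepsilon}$.*

### 2.2 Heights

Let $\mathrm{ht}$ be the absolute logarithmic height, with the Euclidean norm at infinite places. The height of a subspace of $\overline{\mathbb Q}^{\,n}$ is that of its Plücker point. We use the following facts [BG, §§2.8–2.9].

**(H1)** $\mathrm{ht}\,W^\perp=\mathrm{ht}\,W$. Both $W+W'$ and $W\cap W'$ have height at most $\mathrm{ht}\,W+\mathrm{ht}\,W'$.

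**(H2)** (Bombieri–Vaaler.) A subspace $W$ defined over $\mathbb Q$ has a basis of integer vectors $w_i$ with $\sum\log|w_i|_\infty\le\mathrm{ht}\,W$.

On a product of projective spaces, let $\mathcal L=\mathcal O(d_1,\dots,d_m)$ with the Fubini–Study metrics. For an irreducible subvariety $X$, let $\mathrm{ess}_{\mathcal L}X$ be the infimum of those $t$ for which the algebraic points with $\sum d_j\,\mathrm{ht}\,x_j\le t$ are Zariski dense in $X$. For $X$ irreducible over $\mathbb Q$, let $\mathsf h_{\mathcal L}X\ge0$ be its Faltings height, extended additively to cycles. We omit $\mathcal L$ when it is $\mathcal O(1)$ on $\mathbb P^n$.

**(H3)** (Zhang [Z].) $\mathrm{ess}_{\mathcal L}X\le \mathsf h_{\mathcal L}X/\deg_{\mathcal L}X\le(\dim X+1)\,\mathrm{ess}_{\mathcal L}X$.

**(H4)** (Arithmetic Bézout [BGS].) Let $P$ be a section of $\mathcal L^b$ of size $\le H$ that does not vanish on $X$. Then the cycle $X\cdot\operatorname{div}P$ has degree $b\deg_{\mathcal L}X$ and height at most $b\,\mathsf h_{\mathcal L}X+H\deg_{\mathcal L}X$.

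**Lemma 1.** *Let $\mathcal P$ be a set of sections of $\mathcal L^2$ of size $\le H$. Let $Y$ be a geometric component of $X\cap\{\mathcal P=0\}$, of codimension $c$ in $X$, that meets the smooth locus of $X$. Let $\ell$ be the length of $\mathcal O_{X,Y}/(\mathcal P)$, and put $\nu=2^c\deg_{\mathcal L}X$. Then*
$$\ell\deg_{\mathcal L}Y\le\nu,\qquad \ell\deg_{\mathcal L}Y\cdot\mathrm{ess}_{\mathcal L}Y\le\nu\big((\dim X+1)\,\mathrm{ess}_{\mathcal L}X+cH+2c\log\nu\big).$$

*Proof.* Replace $Y$ by the union of its conjugates. Cut $X$ successively by $c$ integer combinations of members of $\mathcal P$, discarding at each stage the components that do not contain $Y$.

Before each cut there are at most $\nu$ components, and on each of them some member of $\mathcal P$ is nonzero. So some combination of at most $\nu$ members, with coefficients in $\{0,\dots,\nu\}$, vanishes on none of them. It has size $\le H+2\log\nu$.

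The $c$ combinations form a regular sequence in $\mathcal O_{X,Y}$, so $Y$ has multiplicity at least $\ell$ in the final cycle. Now apply (H4) and (H3). ∎

For the rest of this section, $n<k$.

**Lemma 2.** *Let $Y\subset\mathbb P^n$ be irreducible over $\mathbb Q$ or over $\overline{\mathbb Q}$. Consider the space of forms of degree $E$ vanishing on $Y$. The sum of its Galois conjugates has a basis of forms of size $\le(2E)^{2k}(\mathrm{ess}\,Y+1)$.*

*Proof.* There are $R\le(2E)^{k-1}$ monomials of degree $E$. The space is the annihilator of at most $R$ evaluation vectors, each of height at most $E(\mathrm{ess}\,Y+1)$. The sum of all its conjugates is a sum of at most $R$ of them. Apply (H1) and (H2). ∎

### 2.3 Hilbert functions

Let $\mathrm{HF}(X,E)$ be the Hilbert function of $X\subset\mathbb P^n$. For $X$ reduced and of pure dimension $\tau$, Chardin [C] proved
$$\mathrm{HF}(X,E)\le\deg X\binom{E+\tau}{\tau}.\tag{1}$$
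The next lemma is a variant of the lower bound in [CP].

**Lemma 3.** *Let $Z\subset\mathbb P^n$ be a $\mathbb Q$-irreducible component, of dimension $\tau$, of the zero set of $c=n-\tau$ rational forms $G_i$ of degree $\le D$. Put $E_0=8k^2D$.*

(a) *For $E\ge E_0$ we have $\mathrm{HF}(Z,E)\ge\frac34\deg Z\binom{E+\tau}\tau$.*

(b) *The differentials of the forms of degree $E_0$ vanishing on $Z$ have rank $c$ at the generic point of $Z$.*

*Proof.* We may assume $c\ge1$. Take generic rational affine coordinates $(y_1,\dots,y_\tau,z_1,\dots,z_c)$, so that $\mathbb Q(Z)$ has degree $\deg Z$ over $\mathbb K=\mathbb Q(y)$. Then $Z$ defines a maximal ideal $\mathfrak m\subset\mathbb K[z]$, which is an isolated common zero of the $G_i^2$.

We claim that polynomials of degree $\le2kD$ in $z$ span
$$\mathcal A=\mathbb K[z]_{\mathfrak m}/(G_1^2,\dots,G_c^2).$$
Consider the Koszul complex of the homogenized $G_i^2$ on $\mathbb P^c_{\mathbb K}$, twisted by $\mathcal O(2kD)$. Its terms have no higher cohomology, so its zeroth hypercohomology is a quotient of the space of forms of degree $2kD$. The complex is exact away from the zero set and resolves $\mathcal A$ near the isolated point $\mathfrak m$. By Mayer–Vietoris, $\mathcal A$ is a direct summand of that hypercohomology. This proves the claim.

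Let $\mathfrak q$ be an ideal with $\mathfrak m^2\subset\mathfrak q\subset\mathfrak m$. Then $\mathbb K[z]/\mathfrak q$ is a quotient of $\mathcal A$, so it has a $\mathbb K$-basis of monomials of degree $\le2kD$. Multiply these by monomials in $y$. For $E\geq E_0$, we find that the image in $\mathbb K[z]/\mathfrak q$ of the polynomials of degree $\le E$ in $(y,z)$ has $\mathbb Q$-dimension at least
$$\dim_{\mathbb K}(\mathbb K[z]/\mathfrak q)\binom{E-2kD+\tau}{\tau}\ge\frac34\dim_{\mathbb K}(\mathbb K[z]/\mathfrak q)\binom{E+\tau}\tau .$$
Taking $\mathfrak q=\mathfrak m$ gives (a).

If (b) fails, the equations of degree $E_0$ do not span $\mathfrak m/\mathfrak m^2$. They then lie in some $\mathfrak q$ with $\dim_{\mathbb K}(\mathbb K[z]/\mathfrak q)=2\deg Z$. So $\mathrm{HF}(Z,E_0)\ge\frac32\deg Z\binom{E_0+\tau}\tau$, contradicting (1). ∎

### 2.4 Taylor expansions

**Lemma 4.** *Let $F=(F_1,\dots,F_c)$ be polynomials in $\xi=(y,z)\in\mathbb A^\tau\times\mathbb A^c$, with $\tau+c<k$, of degree $\le E_0$ and size $\le H$, where $H\ge1$. Put $J=\det(\partial F/\partial z)$ and $D_1=kE_0$. There is a series*
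$$\Xi(\xi;t)=\xi+\sum_{\alpha\ne0}\Xi_\alpha(\xi)t^\alpha,\qquad t=(t_1,\dots,t_\tau),$$
*with $y$-part $y+J^2t$ and with $F(\Xi)=F(\xi)$. The entries of $\Xi_\alpha$ have degree $\le2D_1|\alpha|$ and size $\le H'|\alpha|$, where $H'=(kE_0)^{O(1)}H$.*

*Proof.* Let $F_{\beta\gamma}=\partial_y^\beta\partial_z^\gamma F/\beta!\gamma!$. We take $\Xi=(y+J^2t,\ z+Jw)$, where $w$ is the unique series without constant term satisfying
$$w=-\operatorname{adj}(\partial F/\partial z)\sum_{2|\beta|+|\gamma|\ge2}F_{\beta\gamma}\,J^{2|\beta|+|\gamma|-2}\,t^\beta w^\gamma .$$
Taylor's formula gives $F(\Xi)=F(\xi)$. The coefficient of $t^\beta w^\gamma$ on the right has degree at most $D_1(2|\beta|+|\gamma|-1)$. By induction, $w_\alpha$ has integer coefficients and degree at most $D_1(2|\alpha|-1)$.

Let $R\ge1$ bound the norm $|\cdot|_1$ of each entry on the right, as a polynomial in $\xi,t,w$. We may take $\log R\le(kE_0)^{O(1)}H$. Put $\theta=1/(2R)$, and give a series $\sum f_\alpha t^\alpha$ the submultiplicative norm $\sum|f_\alpha|_1\theta^{2|\alpha|}$. If the entries of $w$ have norm $\le\theta$, those of the right side have norm $\le R\theta^2\le\theta$. Iterating from $w=0$ gives $|w_\alpha|_1\le(2R)^{2|\alpha|}$. ∎

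On $\{F=0,\ J\ne0\}$ the $y_i$ are étale coordinates, with commuting derivations $\partial_i$. For a polynomial $P$, write $P(\Xi)=\sum P_\alpha t^\alpha$. On this set $P_\alpha=J^{2|\alpha|}\partial^\alpha P/\alpha!$.

If the $t_i$ are given norm $e^{-H'}/(2k)$, each coordinate of $\Xi$ has norm at most $2$. Hence
$$\deg P_\alpha\le\deg P+2D_1|\alpha|,\qquad |P_\alpha|_1\le|P|_1\,2^{\deg P}(2ke^{H'})^{|\alpha|}.\tag{2}$$
The same estimates hold block by block for several blocks of variables.

## 3. Proof of Theorem C′

Put
$$m=\lceil8a^3\varepsilon^{-2}\rceil,\qquad M=mk,\qquad A=288\,a\,k^4M^3,\qquad\Theta=A^{kM}.$$
Write $X\preccurlyeq Y$ if $X\le\Theta^{O(1)}Y$, with an exponent depending only on $a$. Let $B=\Theta^{K_1}$, where $K_1=K_1(a)$ exceeds the finitely many exponents that occur below. None of these exponents depends on $K_1$.

### 3.1 A variety in which the point is generic

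**Lemma 5.** *Let $x\in\mathbb P^n(\mathbb Q)$, with $n<k$, and let $N\ge B^{2k+1}$. There are a* level *$i\in\{0,\dots,n\}$ and a $\mathbb Q$-irreducible variety $Z\ni x$ of codimension $i$ with the following properties, where $D=A^i$ and $H=B^{2i-2k}N$.*

(a) *$Z$ is a component of the zero set of $i$ forms of degree $\le D$. Moreover $\deg Z\le D^k$ and $\mathrm{ess}\,Z\le H$.*

(b) *Every form of degree $\le AD$ and size $\le BH$ that vanishes at $x$ vanishes on $Z$.*

*Proof.* We construct forms $G_1,\dots,G_i$ vanishing at $x$ such that every component through $x$ of their zero set has codimension $i$ and satisfies (a). For $i=0$ this holds because $\mathrm{ess}\,\mathbb P^n\le\log k$.

If one of these components satisfies (b), we stop. Otherwise choose, for each of them, a form violating (b). Multiplying by powers of a coordinate that is nonzero at $x$, we may assume that these forms have degree $AD$.

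There are at most $D^k$ components. So some integer combination $G_{i+1}$, of size $\le BH+2k\log D$, vanishes on none of them. By Bézout's theorem, (H3) and (H4), the new components through $x$ have degree $\le(AD)^k$ and essential minimum $\preccurlyeq BH$, hence at most $B^2H$. The process stops at the latest when $Z=\{x\}$. ∎

Order the coordinates so that $x_0\ne0$, and dehomogenize. By Lemmas 2 and 3(b), $Z$ has $i$ equations of degree $\le E_0=8k^2D$ and size $\preccurlyeq H$, with a Jacobian minor $J$ that does not vanish identically on $Z$. This minor has degree at most $D_1=8k^3D\le AD$ and size $\preccurlyeq H$. So $J(x)\ne0$ by (b).

Thus $x$ lies in the smooth set $Z^\circ=Z\cap\{x_0\ne0,\ J\ne0\}$, and Lemma 4 applies with $H'\preccurlyeq H$. Since it has a smooth rational point, $Z$ is geometrically irreducible.

### 3.2 The semistable case

**Proposition 6.** *There do not exist $m$ semistable systems, of dimension $\le k$, slope $\ge\varepsilon$ and sizes $h_j$, with nonzero solutions $x_j$ at scales $N_j$, such that:*

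- *the $N_j$ are powers of $2$, with $N_j\ge B^{2k+1}h_j$ and $N_{j+1}\ge BN_j$;*
- *all the pairs $(x_j,N_j)$ have the same level $i$.*

*Proof.* Suppose they exist. Let $Z_j$, of dimension $\tau_j$, be given by Lemma 5, and put $Z=\prod Z_j$. Set
$$\eta=B^{2i-2k}\le B^{-2},\qquad H_j=\eta N_j\ge Bh_j .$$
Let $T$ be a multiple of $N_m$ and put $d_j=T/N_j$, so that $d_jH_j=\eta T$. We take $T$ so large that the terms of order $\log T$ below are at most $\eta T$.

**Step 1: an auxiliary polynomial.** Let $U_j$ be the degree $d_j$ part of the coordinate ring of $Z_j$. It is a quotient of a semistable symmetric power, so its slope is at least $d_j\varepsilon$.

For each $v$, choose an adapted basis of $U_j$ consisting of monomials in the forms of the $j$-th system at $v$. Products of these give a basis of $U=\bigotimes U_j$. Put $R=\dim U$. Give such a product the *normalized weight* $\sum_j(\text{weight of the $j$-th factor})/d_j$, and let $w_v$ be its mean over the basis. Then $\sum_vw_v\ge\varepsilon m$.

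For a random basis element, the normalized weight is a sum of $m$ independent variables in $[-1,1]$. By Chebyshev's inequality, it is at least $w_v-\varepsilon m/(2a)$ for all but a proportion $4a^2/(\varepsilon^2m)\le1/(2a)$ of the basis.

We seek, for each $v$, a combination $P_v$ of these good basis elements, with all the $P_v$ equal in $U$. There are at least $(a-\frac12)R$ unknowns.

Choose $\dim U_j$ points of $Z_j$, of height $\le H_j+1$, at which evaluation on $U_j\otimes\overline{\mathbb Q}$ is injective. Evaluating on the product of these sets turns our conditions into $(a-1)R$ linear equations. Each has height at most
$$\sum_j d_j(H_j+1+h_j)+\log (2R)\preccurlyeq\eta T.$$
The solution space is defined over $\mathbb Q$ and has dimension $\ge R/2$. By (H1) and (H2), there is a nonzero solution in which every $P_v$ has size $\preccurlyeq\eta T$.

Let $P$ be $P_\infty$ written in the original coordinates. It has size $\preccurlyeq\eta T$ and does not vanish identically on $Z$.

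**Step 2: vanishing at $x=(x_1,\dots,x_m)$.** For $\alpha=(\alpha_1,\dots,\alpha_m)$ with $\alpha_j\in\mathbb N^{\tau_j}$, put $\langle\alpha\rangle=\sum|\alpha_j|/d_j$. Let $\sigma=1/(9aD_1)$. We claim that the dehomogenized $P$ satisfies
$$\partial^\alpha P(x)=0\qquad\text{whenever }\langle\alpha\rangle\le\sigma.\tag{3}$$

By Cramer's rule, the coordinates of $x_j$ have absolute value at most $e^{2N_j}$ at each $v\in S$. Write $x_j=x_{j0}(1,\xi_j)$ and set
$$x_j(t_j)=x_{j0}\big(1,\ \Xi_j(\xi_j;\,x_{j0}^{2D_1}t_j)\big).$$
This is a formal point of the cone over $Z_j$, with constant term $x_j$. By Lemma 4, its coefficient at $t_j^{\alpha_j}$, for $\alpha_j\ne0$, is $S$-integral and has $v$-adic norm at most $e^{7D_1N_j|\alpha_j|}$.

Norm a series by summing the $v$-adic absolute values of its terms, with $t_j$ given radius $e^{-9D_1N_j}$. If $L$ is a form of the $j$-th system at $v$, of weight $c$, then $L(x_j(t_j))$ has norm at most $2e^{h_j-N_jc}$.

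Let $b_\alpha\in\mathbb Z_S$ be the coefficient of $t^\alpha$ in $P(x_1(t_1),\dots,x_m(t_m))$. At the place $v$ we compute it using $P_v$. This gives
$$\sum_{v\in S}\log|b_\alpha|_v\le\Theta^{O(1)}\eta T-\tfrac12\varepsilon mT+9aD_1\langle\alpha\rangle T\le T-4T+T<0 .$$
By the product formula, $b_\alpha=0$. Since $b_\alpha$ is a nonzero multiple of $\partial^\alpha P(x)$, this proves (3).

**Step 3: a product subvariety.** For $0\le l\le M$, let $W_l\subset\prod Z_j^\circ$ be the common zero set of the $\partial^\alpha P$ with $\langle\alpha\rangle\le l\sigma/M$. These are decreasing proper closed subsets containing $x$. Choose a nested chain of geometric components of the $W_l$ through $x$. Since $\dim Z<M$, two consecutive ones coincide, say for $l$ and $l+1$. Let $Y$ be the closure of this component and $c\ge1$ its codimension in $Z$.

Let $\mathcal L=\mathcal O(d_1,\dots,d_m)$ and $\mathcal P=\{P_\alpha:\langle\alpha\rangle\le l\sigma/M\}$. By (2), the members of $\mathcal P$ homogenize to sections of $\mathcal L^2$ of size $\preccurlyeq\eta T$. Lemma 1 gives
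$$\ell\deg_{\mathcal L}Y\le2^c\deg_{\mathcal L}Z,\qquad\ell\deg_{\mathcal L}Y\cdot\mathrm{ess}_{\mathcal L}Y\preccurlyeq\eta T\deg_{\mathcal L}Z.\tag{4}$$
In multi-index notation,
$$\deg_{\mathcal L}Z=\frac{|\tau|!}{\tau!}\,d^\tau\prod_j\deg Z_j\preccurlyeq d^\tau.\tag{5}$$

Call $f=(f_1,\dots,f_m)$ *admissible* if $\overline{\mathbb Q}(Y)$ has a transcendence basis consisting of $f_j$ of the $y$-coordinates of $Z_j$, for each $j$. For admissible $f$ we have
$$\deg_{\mathcal L}Y\ge d^f,\qquad \ell\ge(\sigma/M^2)^c\,d^{\tau-f}.\tag{6}$$
The first inequality holds because the multidegree of $Y$ of type $f$ is a positive integer.

For the second, the derivations belonging to the other $c$ coordinates are transversal to $Y$ at its generic point. Taylor expansion along them gives a local homomorphism
$$\mathcal O_{Z,Y}\to\overline{\mathbb Q}(Y)[[t_1,\dots,t_c]].$$
It is bijective on residue fields and on cotangent spaces, so it is surjective modulo every power of $(t)$. Since $Y$ comes from a component of $W_{l+1}$, the image of the ideal $(\mathcal P)$ involves no monomial $t^\alpha$ with $\langle\alpha\rangle\le\sigma/M$. These monomials include all those whose exponents in block $j$ are at most $\sigma d_j/M^2$. Counting them proves (6).

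By (4)–(6),
$$\mathrm{ess}_{\mathcal L}Y\preccurlyeq\eta T,\qquad d^{f'-f}\preccurlyeq1\quad\text{for all admissible }f,f'.$$
Choose $f'$ greedily starting from the first factor, and $f$ greedily starting from the last. Let $\pi_{\le j}$ and $\pi_{>j}$ be the projections to the indicated factors. Then
$$\gamma_j:=\sum_{r\le j}(f'_r-f_r)=\dim\pi_{\le j}Y+\dim\pi_{>j}Y-\dim Y\ge0,$$
and
$$d^{f'-f}=\prod_{j<m}(d_j/d_{j+1})^{\gamma_j}\ge B^{\sum\gamma_j}.$$
So every $\gamma_j$ is zero: the first $j$ factors are algebraically independent of the others on $Y$. Hence $Y=\prod Y_j$, with $x_j\in Y_j\subset Z_j$ and $\dim Y_j=f_j$. Moreover,
$$\mathrm{ess}\,Y_j\le\mathrm{ess}_{\mathcal L}Y/d_j\preccurlyeq H_j .$$

**Step 4: an equation of low degree.** Now $\deg_{\mathcal L}Y=\frac{|f|!}{f!}d^f\prod\deg Y_j$. The multinomial coefficient in (5) is at most $M^c$ times this one. So (4)–(6) give
$$\prod_j\frac{\deg Y_j}{\deg Z_j}\le\Big(\frac{2M^3}\sigma\Big)^c=\Big(\frac E{2k}\Big)^c,\qquad\text{where }E=AD .$$
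Put $c_j=\tau_j-f_j$. The factors with $c_j=0$ equal $1$. Hence some $j$ has $c_j\ge1$ and $\deg Y_j\le(E/2k)^{c_j}\deg Z_j$. By Lemma 3(a) and (1),
$$\mathrm{HF}(Z_j,E)\ge\tfrac34\deg Z_j\Big(\frac Ek\Big)^{c_j}\binom{E+f_j}{f_j}\ge\tfrac32\deg Y_j\binom{E+f_j}{f_j}>\mathrm{HF}(Y_j,E).$$
So some form of degree $AD$ vanishes on $Y_j$ but not on $Z_j$.

Apply Lemma 2 to $Y_j$. The resulting forms have size $\preccurlyeq H_j$. They all vanish at the rational point $x_j$, and one of them does not vanish on $Z_j$. This contradicts Lemma 5(b). ∎

Let $\mathcal E$ be the set of $j$ for which some semistable system, of dimension $\le k$, slope $\ge\varepsilon$ and some size $h$, has a nonzero solution at scale $2^j\ge B^{2k+1}h$. Sorting these $j$ by level, Proposition 6 gives
$$|\mathcal E|\le km\lceil\log_2B\rceil=O\big(k^3\varepsilon^{-4}\log(2k/\varepsilon)\big).$$
Also $\log B^{2k+1}=O\big(k^3\varepsilon^{-2}\log(2k/\varepsilon)\big)$.

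### 3.3 Reduction to the semistable case

Take any system of dimension $\le k$ and size $h$, with Harder–Narasimhan flag $(V_i)$. We first bound $\mathrm{ht}\,V_i$; compare [EF, Proposition 17.5].

Let $\rho=\dim V_i$. The quotient $\bigwedge^\rho V/\bigwedge^\rho V_i$ is a successive extension of tensor products of exterior powers of the $V_l/V_{l-1}$. These are semistable of slope less than $\deg V_i$. Hence $\bigwedge^\rho V_i$ is the only line in $\bigwedge^\rho V$ of degree at least $\deg V_i$. If $t_v$ is its weight at $v$, it follows that
$$\textstyle\bigwedge^\rho V_i=\bigcap_vF_v^{t_v}\big(\bigwedge^\rho V\big).$$
Each space on the right is spanned by at most $2^k$ wedge products, each of height $\le kh$. By (H1), $\mathrm{ht}\,V_i\le a2^kkh$.

Suppose a solution $x$ at scale $N$ is not annihilated by $V^{\ge\varepsilon}$. Let $V_i$ be the first member of the flag that does not annihilate $x$. Then $V_i/V_{i-1}$ is semistable of slope $\ge\varepsilon$.

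By (H1) and (H2), this quotient has a basis represented by forms $\lambda_1,\dots,\lambda_r\in V_i$ of size $\le 2^{O(k)}h$. For each $v$, it also has an adapted basis whose vectors of weight $t$ are represented by forms in $V_i\cap F_v^t$ of size $\le 2^{O(k)}h$.

Clear denominators using Cramer's rule. Each of the latter forms then becomes an integer combination of the $L_{v,l}$ of weight $\ge t$. Modulo $V_{i-1}$, it also becomes an integer combination of $\lambda_1,\dots,\lambda_r$. Both combinations have size $\le 2^{O(k)}h$.

Thus $(\lambda_1(x),\dots,\lambda_r(x))$ is a nonzero solution at scale $N$ of a semistable system of slope $\ge\varepsilon$ and size $2^{O(k)}h$. If $N=2^j\ge e^\Lambda h$ and $K$ is large, this forces $j\in\mathcal E$. Theorems C′ and C follow. ∎

## 4. Counting approximations

From now on $a\ge2$. Let $\mathbb Q_S=\prod_{v\in S}\mathbb Q_v$, with $|y|=\max_v|y_v|_v$, and embed $\mathbb Z_S$ diagonally.

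**Proposition 7.** *Let $C\ge2$ be a power of $2$. For all but $O(C^7\log^4C)$ of the numbers $n=2^j$, $j\geq 0$, the following holds. For every $x\in\mathbb Q_S$, there are only $O(C\log C)$ elements $r\in\mathbb Z_S$ for which some $S$-unit $u$ satisfies*
$$|u(x-r)|\le e^{-n},\qquad\big|\log|u|_v\big|\le Cn\quad(v\in S).$$
*The implied constants depend only on $a$.*

*Proof.* Put $k=\lceil K_2C\log C\rceil$, where $K_2=K_2(a)$ is large. We apply Theorem C′ with $\varepsilon=1/(2C)$, $h=1$ and $N=2Cn$. This excludes $O(C^7\log^4C)$ values of $n$.

For any other $n$, suppose there are $k$ distinct elements $r_i$ as in the statement, with units $u_i$. Define $p_i\in\mathbb R^S$ by $p_{iv}=n^{-1}\log|u_i|_v$. Then $\sum_vp_{iv}=0$, $|p_{iv}|\le C$, and
$$|r_i-r_j|_v\le\kappa_v\exp\big(-n(1+\min(p_{iv},p_{jv}))\big),\tag{7}$$
where $\kappa_\infty=2$ and $\kappa_v=1$ otherwise. For $i\ne j$, the product formula gives $\sum_v|p_{iv}-p_{jv}|\ge2a-2\log2\ge a$. So the $p_i$ are $1$-separated in the sup norm.

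Let $V=\{\lambda\in\mathbb Q^k:\sum\lambda_i=0\}$, and let $F_v^t$ consist of the vectors supported on $\{i:p_{iv}+1\ge t\}$. If $i(v)$ maximizes $p_{iv}$, an adapted basis is given by the vectors $e_i-e_{i(v)}$, $i\ne i(v)$, with weights $p_{iv}+1$.

Dividing the weights by $2C$ gives a system of dimension $k-1$ and size $1$. By (7), the functional $\lambda\mapsto\sum\lambda_ir_i$ is a solution at scale $N$. We keep the undivided weights and put $W=V/V^{\ge1}$. By Theorem C′ and the definition of $V^{\ge 1}$:

- every $e_i-e_j$ with $i\ne j$ has nonzero image in $W$;
- every subspace $W'\subset W$ satisfies $\deg W'\le\dim W'$.

Put $\rho=\dim W$. We show that $\rho\le2C$ and $k=O(\rho\log C)$. For large $K_2$ this is a contradiction.

*The bound on $\rho$.* Choose a set $I$ of $\rho+1$ indices such that the space $V_I\subset V$ of vectors supported on $I$ maps bijectively to $W$. Then
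$$\rho\ge\deg W\ge\deg V_I=\sum_v\Big(\sum_{i\in I}(p_{iv}+1)-\max_{i\in I}(p_{iv}+1)\Big)\ge a(\rho-C).$$
Hence $\rho\le2C$.

*The bound on $k$.* For $t\in\mathbb R^S$, let $W(t)\subset W$ be spanned by the $e_i-e_j$ with $p_i,p_j\ge t$ coordinatewise. Put $\rho(t)=\dim W(t)$, and let $\mathbf 1_v$ be the $v$-th unit vector. For $\theta\ge0$ we have $W(t+\theta\mathbf 1_v)\subset W(t)\cap F_v^{t_v+1+\theta}$. Therefore
$$\rho(t)\ge\deg W(t)\ge\sum_v\Big((t_v+1)\rho(t)+\int_0^\infty\rho(t+\theta\mathbf 1_v)\,d\theta\Big).\tag{8}$$

Let $\Phi(R)$ be the integral of $\rho(t)$ over the hyperplane $\sum t_v=-R$. The function $\Phi$ is nondecreasing, vanishes for $R<0$, and satisfies $\Phi(R)=O(\rho(R+C)^{a-1})$. Put $\Psi(R)=\int_0^R\Phi$. Integrating (8) over the hyperplane gives
$$a\Psi(R)\le R\,\Phi(R).$$
So $\Psi(R)/R^a$ is nondecreasing. Its limit at infinity is $O(\rho)$. Thus for every $R>0$,
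$$\Phi(R)\le\Psi(2R)/R=O(\rho R^{a-1}).\tag{9}$$

Let $k_R$ be the number of $p_i$ whose nearest neighbour is at distance in $[R,2R)$. For each such $p_i$, consider the open ball of radius $R/2$ about $p_i-3R(1,\dots,1)$ in the hyperplane $\sum t_v=-3aR$. These balls are disjoint. On each of them $\rho(t)\ge1$, because both $p_i$ and its nearest neighbour are $\ge t$. So (9) gives $k_R=O(\rho)$. Summing over dyadic $R\in[1,2C]$ gives $k=O(\rho\log C)$. ∎

## 5. Proof of Theorem A

Constants may now depend on $\Sigma$. Let $g=g_1\cdots g_s$, and let $S$ consist of $\infty$ and the primes dividing $g$. Let $\Gamma\cong\mathbb Z^s$ be the group generated by $\Sigma$.

The solenoid $\mathbb X=\mathbb Q_S/\mathbb Z_S$ is the natural extension of $\mathbb T$. The projection $\pi:\mathbb X\to\mathbb T$ sends a point to $y_\infty\bmod1$, where $y$ is a representative with $y_p\in\mathbb Z_p$ for all finite $p\in S$. Every $\mu\in\mathcal M$ lifts to a $\Gamma$-invariant probability measure on $\mathbb X$. The ball $\Omega=\{|y|\le1/e\}$ injects into $\mathbb X$, and we regard it as a subset of $\mathbb X$.

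Extend $u\mapsto\log|u|_v$ to a linear functional $\chi_v$ on $\Gamma\otimes\mathbb R=\mathbb R^s$. For nonzero $y\in\mathbb Q_S$, put
$$\varphi_y(w)=\min_{v:\,y_v\ne0}\big(-\log|y_v|_v-\chi_v(w)\big),\qquad\delta(y)=\sup_{w\in\mathbb R^s}\varphi_y(w).$$
For $u\in\Gamma$ we have $\varphi_y(u)=-\log|uy|$ and $\delta(uy)=\delta(y)$. We call $\delta(y)$ the *depth* of $y$.

**Lemma 8.** *If $\delta(y)=\infty$, then $u^ty\to0$ as $t\to\infty$, for some $u\in\Gamma$. If $0\le\delta(y)<\infty$, then $\{\varphi_y\ge0\}$ has diameter $O(\delta(y))$.*

*Proof.* In the first case, the open cone on which $\chi_v<0$ for all $v$ with $y_v\ne0$ is nonempty. It therefore contains a lattice point $u$.

In the second case, the concave piecewise linear function $\varphi_y$ attains its maximum at some $w_0$. So there is a relation $\sum_{v\in S'}\theta_v\chi_v=0$, with all $\theta_v>0$, where $S'$ is a nonempty set of places attaining the minimum at $w_0$. We fix one such relation for each of the finitely many possible sets $S'$.

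Since $\chi_p(g)<0$ for every finite $p\in S$, we have $\infty\in S'$. The common kernel of the $\chi_p$, for finite $p\in S'$, is thus a rational subspace on which $\chi_\infty$ vanishes. As $\chi_\infty$ is injective on $\Gamma$, this kernel is zero.

If $\varphi_y(w)\ge0$, then $\chi_v(w-w_0)\le\delta(y)$ for all $v\in S'$. The relation gives $|\chi_v(w-w_0)|=O(\delta(y))$ for these $v$. Hence $w-w_0=O(\delta(y))$. ∎

Let
$$\Omega_j=\{y\in\Omega\setminus\{0\}:2^j\le\delta(y)<2^{j+1}\},\qquad\beta_j=\sup_\nu\nu(\Omega_j),$$
where $\nu$ ranges over the $\Gamma$-invariant probability measures on $\mathbb X$.

**Claim.** *For every sufficiently large power of two $C$, we have $\beta_j=O(C^{1-s}\log C)$ for all but $O(C^7\log^4C)$ values of $j$.*

Let $n=2^{j-1}$ be large and not exceptional in Proposition 7. Let $Q\subset\Gamma$ be the box of radius $\kappa Cn$ about the identity, where $\kappa>0$ is a small constant. Fix $x\in\mathbb Q_S$.

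Suppose $u\in Q$ and the class of $ux$ lies in $\Omega_j$. Then $u(x-r)\in\Omega_j$ for some $r\in\mathbb Z_S$. By Lemma 8, a given $r$ arises from only $O(n^s)$ elements $u$.

Let $u'$ be a lattice point nearest to a maximum point of $\varphi_{x-r}$. Then $\varphi_{x-r}(u')\ge2n-O(1)\ge n$. By Lemma 8, $u'$ lies within $O(n)$ of $u$, so $|\chi_v(u')|\le Cn$ for all $v$. Proposition 7 now shows that only $O(C\log C)$ elements $r$ occur.

Hence the proportion of $u\in Q$ with $ux\in\Omega_j$ is $O(C^{1-s}\log C)$, uniformly in $x$. Integrating against $\nu$ proves the Claim.

Group the $j$ according to the size of $\beta_j$. The Claim gives
$$\sum_j\beta_j\le O(1)+\sum_{C=2,4,8,\dots}O\big(C^{8-s}\log^5C\big),$$
which is finite for $s\ge9$. This is the only place where the bound on $s$ is used.

By Lemma 8 and Poincaré recurrence, the nonzero points of $\Omega$ of infinite depth form a null set for every invariant $\nu$. Since $\delta(y)\ge-\log|y|$,
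$$\sup_\nu\ \nu\{0<|y|\le e^{-2^l}\}\le\sum_{j\ge l}\beta_j\longrightarrow0\qquad(l\to\infty).$$

Finally, if $0<\|\pi(x)\|<\eta$, then $x$ has a representative $y\ne0$ with $|y_\infty|<\eta$ and $y_p\in\mathbb Z_p$. For each integer $t\ge1$,
$$0<|g^ty|\le\max(g^t\eta,\,2^{-t}).$$
Choose $t$ large and then $\eta$ small. Theorem A follows from the invariance of the lifted measure. ∎

## 6. Proof of Corollary B

**(1)** If $x$ and $y$ are independent with law $\mu$, the law of $x-y$ belongs to $\mathcal M$. Apply Theorem A to it with $\varepsilon^2$ in place of $\varepsilon$. This gives
$$\mu(I)^2\le\varepsilon^2+\sum_{x\in I}\mu\{x\}^2\le\varepsilon^2+\mu(I)\max_{x\in I}\mu\{x\},$$
which implies the stated inequality. Upper bounds on the masses of open arcs pass to weak-\* limits. So a limit of members of $\mathcal M$ whose largest atoms tend to $0$ is non-atomic.

**(2)** This is a special case of the last sentence.

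**(3)** Suppose all atoms of $\mu\in\mathcal M$ have mass at most $1/2$. By (1), all arcs of some fixed length have mass at most $3/4$. Hence $|\hat\mu(1)|\le1-c$. Apply this to the image of a non-atomic measure under $x\mapsto nx$, and to the uniform measure on $bG/q$.

**(4)** Distinct ergodic measures are mutually singular, so $x\ne y$ almost surely. Apply Theorem A with $\varepsilon=1/2$ to the law of $x-y$.

**(5)** Partial rigidity means that there are $\theta>0$ and $u_i\in\Sigma\setminus\{1\}$ with
$$\liminf_i\mu(I\cap u_i^{-1}I)\ge\theta\mu(I)$$
for every Borel set $I$. Summing over a partition into short arcs gives
$$\liminf_i\mu\{\|(u_i-1)x\|<\eta\}\ge\theta\qquad\text{for every }\eta>0.$$
If $\mu$ is non-atomic, the law of $(u_i-1)x$ is a non-atomic member of $\mathcal M$, and this contradicts Theorem A. Discrete spectrum, even for a single generator, implies partial rigidity with $\theta=1$.

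**(6)** An ergodic $\mu$ is measure-distal if its natural extension is obtained from the trivial system by a transfinite tower of isometric extensions and inverse limits [Zi]. An ergodic measure with an atom is finitely supported, so suppose that $\mu$ is non-atomic and distal.

Let $\Delta\subset\mathbb T^2$ be the diagonal. By Theorem A, the function $\lambda\mapsto\lambda(\Delta)$ on invariant probability measures of $\mathbb T^2$ is a uniform limit of weak-\* continuous functions. It is therefore continuous.

For a factor $\mathcal Y$ of the natural extension, let $\mu_y$ be the conditional law of $\pi(x)$ given $y\in\mathcal Y$. Put $\lambda_{\mathcal Y}=\int\mu_y\times\mu_y\,dy$. We show by transfinite induction that $\lambda_{\mathcal Y}(\Delta)=0$ along the tower.

This holds for the trivial factor because $\mu$ is non-atomic. It passes to inverse limits by martingale convergence and continuity.

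For an isometric extension $\mathcal Y'=\mathcal Y\times G/G_0$, with $G$ a compact group, define
$$\lambda_\gamma=\iint\mu_{(y,\gamma'G_0)}\times\mu_{(y,\gamma'\gamma G_0)}\,d\gamma'\,dy\qquad(\gamma\in G).$$
These measures are invariant and depend continuously on $\gamma$. Their average is $\lambda_{\mathcal Y}$, and $\lambda_1=\lambda_{\mathcal Y'}$. The continuous nonnegative function $\gamma\mapsto\lambda_\gamma(\Delta)$ has integral zero, so it vanishes at $\gamma=1$.

At the top of the tower, however, $\lambda_{\mathcal Y}(\Delta)=1$. This is a contradiction. ∎

## References

- [AV] F. Amoroso, E. Viada, *Small points on subvarieties of a torus*, Duke Math. J. 150 (2009).
- [B] J. Bourgain, *Exponential sum estimates over subgroups of $\mathbb Z_q^*$, $q$ arbitrary*, J. Anal. Math. 97 (2005).
- [BCZ] Y. Bugeaud, P. Corvaja, U. Zannier, *An upper bound for the G.C.D. of $a^n-1$ and $b^n-1$*, Math. Z. 243 (2003).
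- [BG] E. Bombieri, W. Gubler, *Heights in Diophantine Geometry*, Cambridge, 2006.
- [BGK] J. Bourgain, A. Glibichuk, S. Konyagin, *Estimates for the number of sums and products and for exponential sums in fields of prime order*, J. London Math. Soc. 73 (2006).
- [BGS] J.-B. Bost, H. Gillet, C. Soulé, *Heights of projective varieties and positive Green forms*, J. Amer. Math. Soc. 7 (1994).
- [BJ] P. Burton, K. Juschenko, *Entropic rates from eigenfunction structure for ×2×3*, arXiv:2610.04745.
- [BLMV] J. Bourgain, E. Lindenstrauss, P. Michel, A. Venkatesh, *Some effective results for ×a×b*, Ergodic Theory Dynam. Systems 29 (2009).
- [BP] P. Burton, J. Panangaden, *Formulations of Furstenberg's ×2×3 conjecture in complex analysis and operator algebras*, arXiv:2410.22701.
- [C] M. Chardin, *Une majoration de la fonction de Hilbert et ses conséquences pour l'interpolation algébrique*, Bull. Soc. Math. France 117 (1989).
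- [CP] M. Chardin, P. Philippon, *Régularité et interpolation*, J. Algebraic Geom. 8 (1999).
- [D] C. Deninger, *Invariant measures on the circle and functional equations*, arXiv:1111.6416.
- [EF] J.-H. Evertse, R. Ferretti, *A further improvement of the Quantitative Subspace Theorem*, Ann. of Math. 177 (2013).
- [EiF] M. Einsiedler, A. Fish, *Rigidity of measures invariant under the action of a multiplicative semigroup of polynomial growth on $\mathbb T$*, Ergodic Theory Dynam. Systems 30 (2010).
- [Fa] G. Faltings, *Diophantine approximation on abelian varieties*, Ann. of Math. 133 (1991).
- [Fu] H. Furstenberg, *Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation*, Math. Systems Theory 1 (1967).
- [FW] G. Faltings, G. Wüstholz, *Diophantine approximations on projective spaces*, Invent. Math. 116 (1994).
- [H] M. Hochman, *Dense ×b-orbits from ×a-invariant sets and measures, in zero entropy*, arXiv:2609.21481.
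- [J] A. Johnson, *Measures on the circle invariant under multiplication by a nonlacunary subsemigroup of the integers*, Israel J. Math. 77 (1992).
- [KS] S. Konyagin, I. Shparlinski, *Character Sums with Exponential Functions and their Applications*, Cambridge, 1999.
- [R] D. Rudolph, *×2 and ×3 invariant measures and entropy*, Ergodic Theory Dynam. Systems 10 (1990).
- [Z] S. Zhang, *Positive line bundles on arithmetic varieties*, J. Amer. Math. Soc. 8 (1995).
- [Zi] R. Zimmer, *Ergodic actions with generalized discrete spectrum*, Illinois J. Math. 20 (1976).
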